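# Lévy's Brownian motion on almost hyperbolic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Riemannian manifold indexes a Lévy Brownian field exactly when its geodesic distance has negative type. Real hyperbolic space has this property, and we determine when it survives uniformly small perturbations of the curvature. It survives in dimensions at most four and fails in every higher dimension. As a consequence, the fundamental group of every complete four-manifold with sectional curvature sufficiently close to $-1$ has the Haagerup property. We also obtain homogeneous, non-symmetric spaces that index a Lévy Brownian field.

## 1. Introduction

A *Lévy Brownian field* on a metric space $(M,d)$ is a centred Gaussian field $Z$ with variogram $\operatorname{var}(Z(x)-Z(y))=d(x,y)$. By Schoenberg (1938), it exists if and only if $d$ has *negative type*, that is,
$$\sum_{i,j}c_ic_j\,d(x_i,x_j)\le 0\qquad\text{whenever }\sum_i c_i=0 .$$
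The problem of deciding which Riemannian manifolds have this property goes back to Lévy (1965) and Gangolli (1967). Simply connected surfaces of non-positive curvature have it (Morozova and Chentsov, 1968; see also Chalopin, Chepoi and Naves, 2015). So do real and complex hyperbolic spaces, whereas quaternionic hyperbolic spaces do not (Faraut and Harzallah, 1974). Hjorth, Kokkendorff and Markvorsen (2002) and Lyons (2014) refine the real hyperbolic case. In dimension three and above, these results depend on symmetry and give no information about variable curvature.

The problem has a counterpart in group theory. A group has the *Haagerup property*, called a-T-menability by Gromov (1993), if it acts properly by affine isometries on a Hilbert space. For an infinite group this excludes Kazhdan's property (T); see Cherix et al. (2001). Fundamental groups of real hyperbolic manifolds have the Haagerup property. Those of closed quaternionic hyperbolic manifolds, whose curvature lies in $[-4,-1]$, have (T) (Kostant, 1969).

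Does curvature close to $-1$ force the Haagerup property? In dimension at most three one can appeal to geometrization. From dimension four on, there are arbitrarily pinched closed manifolds with no hyperbolic metric (Gromov and Thurston, 1987). Giralt (2017) cubulated examples of this kind, but we know of no general result.

In this paper we decide, in every dimension, whether almost hyperbolic manifolds must have negative type. We then answer the group-theoretic question in dimension four.

### 1.1. Almost hyperbolic manifolds

Let $\mathrm{Rm}$ be the curvature tensor of a metric $g$, and let $\mathrm{Rm}_0$ be the tensor of constant curvature $-1$ formed from $g$.

**Definition 1.** A complete, simply connected Riemannian manifold is *$\varepsilon$-hyperbolic* if $|\nabla^l(\mathrm{Rm}-\mathrm{Rm}_0)|\le\varepsilon$ everywhere, for all integers $0\le l\le 1/\varepsilon$.

No symmetry or decay at infinity is assumed. Such a manifold need not even be quasi-isometric to hyperbolic space. Examples are given by the homogeneous metrics
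$$g=dt^2+\sum_{i=1}^{n-1}e^{-2a_it}dx_i^2\tag{1}$$
with all $a_i$ close to $1$. Indeed, in the left-invariant orthonormal frame, the components of $\nabla^l(\mathrm{Rm}-\mathrm{Rm}_0)$ are polynomials in the $a_i$ that vanish at $(1,\dots,1)$.

### 1.2. Summary of main results

**Theorem 1.** *There is $\varepsilon>0$ such that every $\varepsilon$-hyperbolic manifold of dimension $2\le n\le4$ has negative type.*

The restriction on the dimension is sharp.

**Theorem 2.** *For every $n\ge5$ and $\varepsilon>0$, some $\varepsilon$-hyperbolic manifold of dimension $n$ does not have negative type.*

If we may change the metric, no assumption on derivatives of the curvature is needed.

**Theorem 3.** *There is $\varepsilon_1>0$ with the following property. Let $(M,g)$ be complete and simply connected, of dimension $2\le n\le4$, with sectional curvature in $[-1-\varepsilon_1,-1+\varepsilon_1]$. Then $M$ has a Riemannian metric of negative type that is bi-Lipschitz to $g$ and invariant under all isometries of $g$.*

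**Corollary 1.** *The fundamental group of a complete four-manifold with sectional curvature in $[-1-\varepsilon_1,-1+\varepsilon_1]$ has the Haagerup property. In particular, it has property (T) only if it is trivial.*

**Corollary 2.** *In dimensions three and four there are homogeneous, non-symmetric Riemannian manifolds that index a Lévy Brownian field.*

Our constants are not explicit. We do not decide whether Corollary 1 holds for $n\ge5$. Theorem 2 shows only that the geodesic distance of an almost hyperbolic metric need not supply the required kernel there.

The proof of Theorem 1 differentiates $d(x,y)$, in both variables, along the geodesic flow towards a point at infinity. The resulting kernel decays almost like $e^{-2d}$. Volume grows almost like $e^{(n-1)d}$, so the kernel is bounded on $L^2$ at large scales when $2>(n-1)/2$. Its positivity can then be tested on balls of a fixed radius. For this last step we use the IMS localization formula (Cycon et al., 1987), with the usual ray construction of partitions of unity for property A of Yu (2000).

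### 1.3. Outline of the paper

Section 2 collects the geometric estimates, with the routine proofs placed in the Appendix. Section 3 proves a coercivity inequality in hyperbolic space. Theorems 1 and 3 and the corollaries are proved in Section 4, and Theorem 2 in Section 5.

## 2. The flow towards a point at infinity

### 2.1. Notation and terminology

Throughout Sections 2–4, $2\le n\le4$ and $s=(n+1)/2$. Unless stated otherwise, $M$ is $\varepsilon$-hyperbolic with $\varepsilon$ sufficiently small. In particular, its curvature lies in $[-b^2,-a^2]$, where $a=0.99$ and $b=1.01$. Only finitely many derivatives will be used. Constants $c,C>0$ depend only on $n$ and on the number of derivatives.

Fix a ray $\gamma$, and put
$$B(x)=\lim_{t\to\infty}\bigl(t-d(x,\gamma(t))\bigr),\qquad X=\nabla B .$$
The flow lines of $X$ are the unit speed geodesics asymptotic to $\gamma$; denote the flow by $\phi_t$. Flow lines starting on the same level set of $B$ approach each other at rate $e^{-at}$ (Heintze and Im Hof, 1977).

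The model space is $\mathbb H^n=\{(\xi,z):\xi\in\mathbb R^{n-1},\ z>0\}$, with metric $g_0$, distance $d_0$ and field $X_0=z\partial_z$.

For a compactly supported signed measure $\mu$ of total mass zero, define
$$E(\mu)=-\iint d(x,y)\,d\mu(x)\,d\mu(y),$$
and write $E_0$ for the same quantity in $\mathbb H^n$. If $\nu$ has a compactly supported $C^1$ density, define $X^*\nu$ by $\int u\,d(X^*\nu)=\int Xu\,d\nu$. This measure has mass zero, and
$$Q(\nu):=E(X^*\nu)=\iint K\,d\nu\,d\nu,\qquad K(x,y)=-X_xX_y\,d(x,y).\tag{2}$$
Here $K=O(1/d)$ near the diagonal. Since $n\ge2$, the differentiation produces no singular part.

Choose a maximal $1$-separated set $\{p_i\}$ and a partition of unity $\theta_i$ subordinate to the balls $B(p_i,2)$, with uniformly bounded derivatives. Put
$$\|\nu\|^2=\sum_i\|\theta_i\nu\|_{H^{-s}(\mathbb R^n)}^2,$$
where the $i$th term is computed in normal coordinates at $p_i$. We use the same definition in $\mathbb H^n$.

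The space $H^{-s}$ is locally invariant under smooth multipliers and changes of coordinates, and the balls have bounded overlap. Hence another choice of net changes $\|\nu\|$ by at most a factor $C$. So does transport by a diffeomorphism that is almost isometric in $C^k$ for large $k$. This factor does not depend on the size of the support.

### 2.2. Properties of $d$ and $K$

**Proposition 1.** *Fix $k$.*

*(a) We have $|\nabla^l d|\le C$ on $\{(x,y):d(x,y)\ge1\}$ and $|\nabla^lB|\le C$ on $M$, for $1\le l\le k$.*

*(b) Given $R>1$ and $\delta>0$, the following holds when $\varepsilon$ is small enough. For each $p\in M$ there is an embedding $\Psi$ of the hyperbolic ball of radius $R$ about $(0,1)$ into $M$, with image containing $B(p,R-1)$ and with $\Psi^*X=X_0$. Moreover, $\Psi^*g$ and $d(\Psi\cdot,\Psi\cdot)^2$ are $\delta$-close in $C^k$ to $g_0$ and $d_0^2$.*

In a chart, write $D^{\alpha,\beta}=(\partial_x+\partial_y)^\alpha\partial_y^\beta$. The function $d^2$ vanishes to second order on the diagonal and is comparable to $|x-y|^2$. Taylor's formula therefore gives, on normal coordinate balls of a fixed radius,
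$$|D^{\alpha,\beta}d|\le C|x-y|^{1-|\beta|},\qquad |D^{\alpha,\beta}K|\le C|x-y|^{-1-|\beta|}.\tag{3}$$
In the chart $\Psi$, the identity $d-d_0=(d^2-d_0^2)/(d+d_0)$ similarly gives
$$|D^{\alpha,\beta}(d-d_0)|\le C_R\,\delta\,|x-y|^{1-|\beta|}.\tag{4}$$

The next estimate is the reason for differentiating along $X$.

**Proposition 2.** *If $r=d(x,y)\ge2$, then $|\nabla^lK(x,y)|\le Ce^{-1.8r}$ for $0\le l\le6$.*

*Proof.* Move $y$ with velocity $v$. The unit direction from $x$ to $y$ then changes with velocity $J'(0)$, where $J$ is the normal Jacobi field with $J(0)=0$ and $J(r)=v^\perp$. Rauch's theorem gives $|J'(0)|\le a|v^\perp|/\sinh ar$. Hence
$$|K(x,y)|\le\frac{a}{\sinh ar}\,\sin\alpha\,\sin\beta,$$
where $\alpha$ and $\beta$ are the angles at $x$ and $y$ of the triangle with third vertex $\gamma(\infty)$.

Consider a triangle in curvature $-a^2$ with semiperimeter $\sigma$. The angles adjacent to a side of length $r$ satisfy
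$$\tan\frac{\bar\alpha}2\,\tan\frac{\bar\beta}2=\frac{\sinh a(\sigma-r)}{\sinh a\sigma}\le e^{-ar}.$$
Angles in $M$ are at most their comparison angles. Apply this to the triangle $x,y,\gamma(t)$ and let $t\to\infty$. Since $\sin\alpha\le2\tan(\alpha/2)$, we obtain $\sin\alpha\sin\beta\le4e^{-ar}$. Thus $|K|\le Ce^{-1.98r}$ for $r\ge1$.

By Proposition 1(a), the derivatives of $K$ up to order $66$ are bounded for $r\ge1$. The Landau–Kolmogorov inequality on balls of fixed radius now bounds those of order at most $6$ by $Ce^{-1.98(1-6/66)r}=Ce^{-1.8r}$. ∎

The bound $n\le4$ enters through the following proposition.

**Proposition 3.** *The matrix $\bigl(e^{-1.7\,d(p_i,p_j)}\bigr)_{i,j}$ has norm at most $C$ on $\ell^2$.*

*Proof.* Let $y$ be at distance $r$ from $x$, in a direction making angle $\alpha$ with $X(x)$. Hinge comparison gives
$$e^{a(B(x)-B(y))}\ge\cosh ar-\cos\alpha\,\sinh ar\ge e^{ar}\sin^2(\alpha/2).\tag{5}$$
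Put $\lambda=0.45(n-1)$. Integrating in polar coordinates and using volume comparison,
$$\int_M e^{-1.7\,d(x,y)}e^{\lambda(B(y)-B(x))}\,dy\le C\int_0^\infty e^{((n-1)b-1.7-\lambda)r}\,dr\int_0^\pi\frac{\sin^{n-2}\alpha}{\sin(\alpha/2)^{2\lambda/a}}\,d\alpha .$$
The first integral converges because $(n-1)b-\lambda=0.56(n-1)\le1.68$. The second converges because $2\lambda/a<n-1$.

The balls $B(p_j,1/2)$ are disjoint and have volume at least $c$. The same bound therefore holds for the sum over $y=p_j$. Schur's test with weights $e^{\lambda B(p_j)}$ completes the proof. ∎

### 2.3. Singular kernels and partitions of unity

We need a standard estimate for kernels with a singularity of the size of $|x-y|$.

**Proposition 4.** *Let $\kappa$ be supported in a fixed bounded subset of $\mathbb R^n\times\mathbb R^n$. Suppose that $|D^{\alpha,\beta}\kappa|\le\delta|x-y|^{1-|\beta|}$ for $|\alpha|+|\beta|\le14$. Then*
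$$\Bigl|\iint\kappa\,d\nu\,d\nu'\Bigr|\le C\delta\,\|\nu\|_{H^{-s}}\|\nu'\|_{H^{-s}},$$
*where $C$ may also depend on the bounded set.*

**Proposition 5.** *Fix $k\ge3$. For all sufficiently large $T$ there are functions $\chi_p$, $p\in M$, supported in $B(p,T+2)$, such that*
$$\int_M\chi_p(x)^2\,dp=1,\qquad\int_M|\nabla^l\chi_p(x)|^2\,dp\le C/T\quad(1\le l\le k),$$
*and $\int_M\|\chi_p\nu\|^2\,dp\ge c\|\nu\|^2$. The constants do not depend on $T$.*

## 3. Energy in hyperbolic space

In the model space, the energy controls both the measure $X_0^*\nu$ and its flux $\nu$.

**Proposition 6.** *Let $\nu$ have a compactly supported $C^1$ density on $\mathbb H^n$, and let $\mu=X_0^*\nu$. Then*
$$E_0(\mu)\ge c\bigl(\|\mu\|^2+\|\nu\|^2\bigr).$$

*Proof.* Associate to $(\xi,z)$ the circle $\{(\xi,w):|w|=z\}$ in $\mathbb R^{n-1}\times\mathbb R^2=\mathbb R^{n+1}$. Let $\tilde\mu$ be obtained by spreading $\mu$ uniformly over these circles. We regard functions on $\mathbb H^n$ as rotation invariant functions on $\mathbb R^{n+1}$.

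Points $\tilde x,\tilde y$ on two such circles, at angle $\varphi$, satisfy
$$|\tilde x-\tilde y|^2=2zz'(\cosh d_0-\cos\varphi).$$
By Jensen's formula, the mean of $\log\bigl(2(\cosh d_0-\cos\varphi)\bigr)$ over $\varphi$ is $d_0$. Since $\mu$ has mass zero, the Fourier formula for logarithmic energy (Landkof, 1972) yields
$$E_0(\mu)=-2\iint\log|\tilde x-\tilde y|\,d\tilde\mu\,d\tilde\mu=c_n\int_{\mathbb R^{n+1}}|\hat{\tilde\mu}(\zeta)|^2|\zeta|^{-2s}\,d\zeta,$$
with $c_n>0$. Thus, for rotation invariant $u\in C_c^\infty(\mathbb R^{n+1})$,
$$\Bigl|\int u\,d\mu\Bigr|\le C\,E_0(\mu)^{1/2}\,\|u\|_{\dot H^s(\mathbb R^{n+1})}.\tag{6}$$

Let $h=\sum_i\theta_ih_i$ be a finite sum, where $h_i\in C_c^\infty(\mathbb R^n)$ is read in normal coordinates at $p_i$. Define
$$Ih(\xi,z)=-\int_z^\infty h(\xi,z')\,\frac{dz'}{z'} .$$
Then $X_0Ih=h$. Also $Ih$ has bounded support and is independent of $z$ near $z=0$, so $Ih\in C_c^\infty(\mathbb R^{n+1})$. Let $z_i$ be the height of $p_i$. We claim that, for every integer $m\ge1$,
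$$\|h\|_{\dot H^m}^2+\|Ih\|_{\dot H^m}^2\le C\sum_i z_i^{2(s-m)}\|h_i\|_{H^m}^2.\tag{7}$$

Lebesgue measure on $\mathbb R^{n+1}$ corresponds to $2\pi z\,dz\,d\xi=2\pi z^{2s}\,d\mathrm{vol}_{g_0}$. A Euclidean derivative of order $m$ of a rotation invariant function $u$ is a combination, with bounded coefficients, of terms
$$z^{|\alpha|-m}\,\partial_\xi^\alpha(z\partial_z)^ju,\qquad|\alpha|+j\le m,$$
in which $j\ge1$ unless $|\alpha|=m$.

For $u=h$, each term is bounded by $Cz^{-m}$ times hyperbolic derivatives of $h$ of order at most $m$. This gives the bound for $h$ in (7). For $u=Ih$, the terms with $j\ge1$ are of the same kind, because $z\partial_zIh=h$. The remaining terms are $I\partial_\xi^\alpha h$ with $|\alpha|=m$. They are controlled by Hardy's inequality
$$\int_0^\infty|If|^2\,z\,dz\le\int_0^\infty|f|^2\,z\,dz .$$
This proves (7).

If $s$ is an integer, take $m=s$. Otherwise use complex interpolation between $m=s-\frac12$ and $m=s+\frac12$ (Bergh and Löfström, 1976, Chapters 5–6). The weights cancel, and in both cases
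$$\|h\|_{\dot H^s}^2+\|Ih\|_{\dot H^s}^2\le C\sum_i\|h_i\|_{H^s}^2 .$$
Now apply (6) to $u=h$ and to $u=Ih$, noting that $\int Ih\,d\mu=\int h\,d\nu$. Taking the supremum over $\sum_i\|h_i\|_{H^s}^2\le1$ proves the proposition. ∎

## 4. Negative type in dimensions at most four

**Proof of Theorem 1.** We first show that $Q(\nu)\ge0$ for every $\nu$ with a compactly supported $C^1$ density. Take $\chi_p$ from Proposition 5 and put
$$\Lambda(x,y)=1-\int_M\chi_p(x)\chi_p(y)\,dp=\frac12\int_M\bigl(\chi_p(x)-\chi_p(y)\bigr)^2\,dp .$$
By (2),
$$Q(\nu)=\int_MQ(\chi_p\nu)\,dp+\iint K\Lambda\,d\nu\,d\nu.\tag{8}$$

*The error term.* Insert $\theta_i(x)\theta_j(y)$ in the last integral. Use also cutoffs that equal $1$ on $B(p_i,2)$ and $B(p_j,2)$ and are supported in the concentric balls of radius $3$. Put $r_{ij}=d(p_i,p_j)$.

If $r_{ij}\le8$, Proposition 5 gives $|D^{\alpha,\beta}\Lambda|\le CT^{-1}|x-y|^{2-|\beta|}$ in normal coordinates. Together with (3), this shows that the localized kernel $K\Lambda$ satisfies the hypothesis of Proposition 4 with $\delta=C/T$.

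If $r_{ij}>8$, the derivatives of $\Lambda$ of order at most $6$ are bounded by $CT^{-1}(1+r_{ij})^2$. By Proposition 2, those of the localized kernel are bounded by $CT^{-1}e^{-1.7r_{ij}}$. Three derivatives in each variable suffice to bound the form on $H^{-s}\times H^{-s}$, since $s\le3$.

In both cases the $(i,j)$ term is at most
$$CT^{-1}e^{-1.7r_{ij}}\,\|\theta_i\nu\|_{H^{-s}}\|\theta_j\nu\|_{H^{-s}} .$$
Proposition 3 therefore gives
$$\Bigl|\iint K\Lambda\,d\nu\,d\nu\Bigr|\le\frac CT\,\|\nu\|^2.\tag{9}$$

*The main term.* Fix $p$, and use the chart $\Psi$ of Proposition 1(b) with $R=T+10$. Since $\Psi^*X=X_0$, in this chart
$$\mu_p:=X^*(\chi_p\nu)=X_0^*(\chi_p\nu).$$
By (4) and Proposition 4, $|E(\mu_p)-E_0(\mu_p)|\le C_T\,\delta\,\|\mu_p\|^2$. If $\delta$ is small enough in terms of $T$, Proposition 6 absorbs this error and gives
$$Q(\chi_p\nu)=E(\mu_p)\ge c\,\|\chi_p\nu\|^2,$$
with $c$ independent of $T$ and $p$.

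Integrate over $p$, and use Proposition 5, (8) and (9). We obtain
$$Q(\nu)\ge(c-C/T)\,\|\nu\|^2 .$$
Now fix $T$ so large that $c-C/T>0$, then $\delta$, and finally $\varepsilon$. This proves $Q\ge0$.

*Passage to point masses.* Let $x_1,\dots,x_m\in M$ and $\sum c_i=0$. For large $\tau$, put $t_i=\tau-B(x_i)$ and $x_i'=\phi_{t_i}(x_i)$. Choose smooth probability densities $\lambda_i$ concentrated near $x_i$, and set
$$\nu=-\sum_ic_i\int_0^{t_i}(\phi_t)_*\lambda_i\,dt .$$
Then $X^*\nu=\sum_ic_i\bigl(\lambda_i-(\phi_{t_i})_*\lambda_i\bigr)$. Letting $\lambda_i\to\delta_{x_i}$ gives
$$E\Bigl(\sum_ic_i(\delta_{x_i}-\delta_{x_i'})\Bigr)\ge0 .$$
As $\tau\to\infty$, the mutual distances of the $x_i'$ tend to zero. Because $\sum c_i=0$, the contribution of all terms containing a primed point tends to zero as well. Hence $\sum c_ic_j\,d(x_i,x_j)\le0$. ∎

**Proof of Theorem 3.** We smooth the metric by Ricci flow, following Bemelmans, Min-Oo and Ruh (1984). By Shi (1989), there is $t_0=t_0(n)>0$ such that a complete Ricci flow $g(t)$ with $g(0)=g$ exists on $[0,t_0]$. Its curvature is uniformly bounded, $g(t_0)$ is bi-Lipschitz to $g$, and $|\nabla^l\mathrm{Rm}|\le C_l$ at time $t_0$. Such flows are unique (Chen and Zhu, 2006), so every isometry of $g$ preserves $g(t)$.

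Let $W$ be the difference between the curvature operator and the operator of constant curvature $-1/(1+2(n-1)t)$. The latter solves the reaction equation associated with
$$\partial_t\mathrm{Rm}=\Delta\mathrm{Rm}+\mathrm{Rm}*\mathrm{Rm}.$$
Consequently $(\partial_t-\Delta)|W|^2\le C|W|^2$. The maximum principle for bounded subsolutions gives $|W|\le C\varepsilon_1$ at time $t_0$.

Interpolation with Shi's bounds makes any given finite number of derivatives of $W$ arbitrarily small as $\varepsilon_1\to0$. Thus $g'=g(t_0)/(1+2(n-1)t_0)$ is $\varepsilon$-hyperbolic when $\varepsilon_1$ is small, and Theorem 1 applies. ∎

**Proof of Corollaries 1 and 2.** Apply Theorem 3 to the universal cover $M$. By Schoenberg's theorem there is a map $f$ from $M$ to a Hilbert space with $\|f(x)-f(y)\|^2=d_{g'}(x,y)$. Each deck transformation induces an affine isometry of the closed affine span of $f(M)$. This action is proper, since the deck action is proper and $d_{g'}\ge c\,d_g$. A discrete group with both the Haagerup property and (T) is finite. A finite group acting freely by isometries on $M$ is trivial, by Cartan's fixed point theorem. This proves Corollary 1.

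For Corollary 2, take (1) with the $a_i$ close to $1$ and not all equal. Theorem 1 applies. The curvature is non-constant and strictly quarter-pinched, so the space is not symmetric. ∎

## 5. Failure of negative type in dimensions at least five

We perturb hyperbolic space in a layer between two horospheres. Suitable measures placed around the layer then interact with the wrong sign, and the interaction is not integrable when $n\ge5$.

**Proof of Theorem 2.** Put $q=n-1\ge4$. Let $\psi\ge0$ be a non-zero smooth function supported in $(-2,-1)$. On $\mathbb R^q\times\mathbb R$ define
$$g=dt^2+\sum_{i=1}^q\frac{dx_i^2}{h_i(t)},\qquad h_1=e^{2t}(1+\eta\psi),\quad h_2=e^{2t}(1-\eta\psi),\quad h_i=e^{2t}\ \ (i\ge3).$$
This metric is invariant under horizontal translations and is hyperbolic outside $-2<t<-1$. It is therefore $\varepsilon$-hyperbolic for small $\eta>0$.

For $j=1,2,3$, put $t_j=-j$ and $\sigma_j=\operatorname{diag}\bigl(\int_{t_j}^0h_i\,dt\bigr)_i$. Choose $c_1,c_2,c_3$, not all zero, with
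$$\sum_jc_j=\sum_jc_je^{2t_j}=0 .$$
Then $c_2+c_3=-c_1\ne0$. Hence $A=\sum_jc_j\sigma_j$ is a non-zero multiple of $\operatorname{diag}(1,-1,0,\dots,0)$. We compute, for large $|\xi|$, the function
$$D(\xi)=\sum_{j,k}c_jc_k\,d\bigl((0,t_j),(\xi,t_k)\bigr).$$

*Reduction to a minimum.* The distance between $(0,0)$ and $(\xi,0)$ is $F(\xi)=2\operatorname{arsinh}(|\xi|/2)$, since the hyperbolic geodesic between these points stays in $t\ge0$.

Let $L_j(u)=d((0,t_j),(u,0))$. This is an even smooth function, and its gradient is the conserved horizontal momentum $p=(\dot x_i/h_i)_i$ of the connecting geodesic. In particular, its only critical point is $0$. For small $p$,
$$u_i=\int_{t_j}^0\frac{p_i\,h_i}{\sqrt{1-\sum_lp_l^2h_l}}\,dt,\qquad\text{so that}\qquad u=\sigma_jp+O(|p|^3).\tag{10}$$
Thus $0$ is a non-degenerate minimum of $L_j$.

A path in $t\le0$ has length at least $1/\sqrt2$ times its horizontal displacement. Since $F$ grows logarithmically, for large $|\xi|$ the geodesic from $(0,t_j)$ to $(\xi,t_k)$ reaches $t=0$. Therefore
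$$d\bigl((0,t_j),(\xi,t_k)\bigr)=\min_{u,v}\bigl[L_j(u)+F(\xi-u-v)+L_k(v)\bigr].$$

Take $u$ and $\xi-v$ to be the first and last crossings of $t=0$. Comparison with $u=v=0$, together with $F(\xi)\le F(\xi-u-v)+F(u+v)$, gives
$$(|u|+|v|)/\sqrt2\le6+F(u+v).$$
So $u$ and $v$ stay bounded. The equations $\nabla L_j(u)=\nabla L_k(v)=\nabla F(\xi-u-v)$ then show that $u,v=O(|\xi|^{-1})$.

*Expansion of the minimum.* Write $\omega=\xi/|\xi|$, and now let
$$p=\nabla F(\xi)=\frac{2\omega}{|\xi|}+O(|\xi|^{-3}),\qquad H=\nabla^2F(\xi)=\frac{2(\mathrm{Id}-2\omega\omega^T)}{|\xi|^2}+O(|\xi|^{-4}).$$
The expression to be minimized equals
$$F(\xi)+\bigl[L_j(u)-p\cdot u\bigr]+\bigl[L_k(v)-p\cdot v\bigr]+\rho(u+v).$$
For $w=O(|\xi|^{-1})$, the remainder satisfies $\rho(w)=\frac12w^THw+O(|\xi|^{-6})$ and $\nabla\rho(w)=O(|\xi|^{-3})$.

By (10), the two brackets have non-degenerate local minima $W_j(p)$ and $W_k(p)$, attained at $\sigma_jp+O(|\xi|^{-3})$ and $\sigma_kp+O(|\xi|^{-3})$. Evaluating $\rho$ at these minimizers gives the full minimum up to an error $O(|\nabla\rho|^2)$. Hence
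$$d\bigl((0,t_j),(\xi,t_k)\bigr)=F(\xi)+W_j(p)+W_k(p)+\tfrac12\,p^T(\sigma_j+\sigma_k)H(\sigma_j+\sigma_k)p+O(|\xi|^{-6}).$$
Terms that do not depend on both $j$ and $k$ cancel in $D$. This leaves
$$D(\xi)=p^TAHAp+O(|\xi|^{-6})=\frac8{|\xi|^4}\Bigl(|A\omega|^2-2(\omega^TA\omega)^2\Bigr)+O(|\xi|^{-6}).$$

*Conclusion.* Since $\operatorname{tr}A=0$, the mean of the bracket over the unit sphere is
$$\frac{\operatorname{tr}A^2}{q}-\frac{4\operatorname{tr}A^2}{q(q+2)}=\frac{q-2}{q(q+2)}\,\operatorname{tr}A^2>0 .$$
So the mean of $D$ over the sphere of radius $r$ is at least $cr^{-4}$ for large $r$.

Let $U_N\subset\mathbb R^q$ be the ball of radius $N$ about $0$. Let $\mu_N$ be the product of Lebesgue measure on $U_N$ with $\sum_jc_j\delta_{t_j}$. This measure has mass zero, and
$$\frac1{|U_N|}\iint d(x,y)\,d\mu_N(x)\,d\mu_N(y)=\int_{\mathbb R^q}D(\xi)\,\frac{|U_N\cap(U_N+\xi)|}{|U_N|}\,d\xi .$$
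The weight on the right is radial, lies in $[0,1]$, and tends to $1$ as $N\to\infty$. Also $D$ is locally bounded, and $\int^\infty r^{-4}r^{q-1}\,dr=\infty$ for $q\ge4$. By Fatou's lemma, applied to the spherical means, the right side tends to $+\infty$.

Fix $N$ for which it is positive. Approximating $\mu_N$ by finitely supported measures of mass zero shows that $d$ does not have negative type. ∎

## Appendix: Proofs

**Proof of Proposition 1.** In geodesic normal coordinates, the Jacobi equation and its derivatives determine the metric from the curvature. So, as $\varepsilon\to0$, the metric converges to $g_0$ in every $C^k$ on balls of any fixed radius, uniformly in the centre. The same holds for $d^2$, by smooth dependence of geodesics on the metric and the inverse function theorem. This proves the bound on $d$ in (a) when $d\le4$.

For a longer geodesic from $x_0$ to $y_0$, choose equally spaced points $x_0=q_0,\dots,q_m=y_0$ with spacing $h\in[1,2]$. Parametrize hypersurfaces orthogonal to the geodesic at $q_1,\dots,q_{m-1}$ by $u_i\in\mathbb R^{n-1}$, using the exponential map and a parallel frame. Let $L(x,u,y)$ be the length of the broken geodesic through $x,u_1,\dots,u_{m-1},y$.

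Each component of $\partial_uL$ involves only three consecutive points. As a map between $\ell^\infty$ spaces, $\partial_uL$ therefore has derivatives bounded independently of $m$. It vanishes at $(x_0,0,y_0)$.

In hyperbolic space, $\partial_u^2L$ at this point is block tridiagonal, with blocks $2\coth h\cdot\mathrm{Id}$ and $-\mathrm{Id}/\sinh h$. We have
$$2\coth h-2/\sinh h=2\tanh(h/2)>0.9 .$$
For small $\varepsilon$, the inverse of $\partial_u^2L$ in $M$ thus has $\ell^\infty$ operator norm at most $2$.

The implicit function theorem gives a critical point $u(x,y)$ with uniformly bounded derivatives. The corresponding broken geodesic has no corners, so it is the geodesic from $x$ to $y$. Hence $\nabla_xd(x,y)$ is minus the unit direction from $x$ to $u_1(x,y)$, and its derivatives are bounded. The same applies to $\nabla_yd$. The bound on $B$ follows by the Arzelà–Ascoli theorem, proving (a).

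For (b), identify $T_pM$ isometrically with $T_{(0,1)}\mathbb H^n$ so that $X(p)$ corresponds to $X_0$, and use normal coordinates on a much larger ball. The comparison (5) and its reverse hold with the upper and lower curvature bounds of $M$, respectively. They show that $B-B(p)\to\log z$ uniformly on this ball as $\varepsilon\to0$. By (a), the convergence holds in $C^k$ for every fixed $k$, and so $X\to X_0$ in $C^k$.

In these coordinates define $\Psi(\xi,z)=\phi_{\log z}(\xi,1)$. Then $\Psi^*X=X_0$, and $\Psi$ converges to the identity in $C^k$ on the ball of radius $R$. This proves (b). ∎

**Proof of Proposition 4.** Write $\kappa(x,x-w)$ as a sum of smooth pieces supported where $|w|\asymp2^{-j}$, with $j$ bounded below. Take Fourier transforms in $(x,w)$, with dual variables $(\eta,\zeta)$. Integration by parts bounds the transform of the $j$th piece by
$$C\delta\,2^{-j(n+1)}\,(1+2^{-j}|\zeta|)^{-n-2}\,(1+|\eta|)^{-n-4}.$$
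This uses $2n+6\le14$ derivatives. The sum over $j$ is at most $C\delta(1+|\zeta|)^{-2s}(1+|\eta|)^{-n-4}$.

Since $(1+|\zeta|)^{-s}\le(1+|\eta|)^s(1+|\zeta+\eta|)^{-s}$, the bilinear form is bounded by
$$C\delta\iint(1+|\eta|)^{s-n-4}\,\frac{|\hat\nu(\zeta+\eta)|}{(1+|\zeta+\eta|)^s}\,\frac{|\hat\nu'(\zeta)|}{(1+|\zeta|)^s}\,d\zeta\,d\eta .$$
Apply the Cauchy–Schwarz inequality in $\zeta$, and then integrate in $\eta$, using $s\le3$. ∎

**Proof of Proposition 5.** Define $F_x\in L^2(M)$ by
$$F_x(p)=\bigl(1-\operatorname{dist}(p,\{\phi_tx:0\le t\le T\})\bigr)_+ .$$
Then $\|F_x\|_{L^2}^2\ge cT$. If $d(x,y)\le1$, the two flow lines converge exponentially after a shift of parameter by at most $1$. So $|F_x-F_y|\le Ce^{-at}$ near $\phi_tx$, except in regions of bounded volume around the two ends. Hence $\|F_x-F_y\|_{L^2}\le C$.

Let $m(x,y)$ be a smooth bump function of $d(x,y)$, supported in $d\le1$ and normalized so that $\int m(x,y)\,dy=1$. Put $G_x=\int m(x,y)F_y\,dy$. For $l\ge1$,
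$$\nabla_x^lG_x=\int\nabla_x^lm(x,y)\,(F_y-F_x)\,dy,$$
which has $L^2$ norm at most $C$. Also $\|G_x\|_{L^2}\ge c\sqrt T$ for large $T$. The functions
$$\chi_p(x)=G_x(p)/\|G_x\|_{L^2}$$
therefore have the stated support, normalization and derivative bounds.

For the last assertion, let $\tilde\theta_i$ be a cutoff equal to $1$ on the support of $\theta_i$, and let $\|h\|_{H^s}\le1$. Since $s>n/2$, the space $H^s$ is an algebra. Using $\int\chi_p^2\,dp=1$, we get
$$\Bigl|\int h\,\theta_i\,d\nu\Bigr|\le C\int_M\|\tilde\theta_i\chi_p\|_{H^s}\,\|\theta_i\chi_p\nu\|_{H^{-s}}\,dp\le C\Bigl(\int_M\|\theta_i\chi_p\nu\|_{H^{-s}}^2\,dp\Bigr)^{1/2}.$$
The second step holds because $\int_M\|\tilde\theta_i\chi_p\|_{H^3}^2\,dp\le C$. Take the supremum over $h$, square, and sum over $i$. ∎
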